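\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exa}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\opn}{\operatorname}
\newcommand{\cat}[1]{\mathsf{#1}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\Dm}{\cat{D}^{-}_{\mathrm{f}}}
\newcommand{\Db}{\cat{D}^{\mathrm{b}}_{\mathrm{f}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Growth of Betti numbers over commutative DG rings}
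\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a finitely generated module of infinite projective dimension over a commutative noetherian local ring. We prove that there are a real number $\kappa\ge 1$ and an integer $d\ge 1$ such that, for large $n$, the $n$-th Betti number of $M$ lies between two positive constant multiples of $n^{d-1}\kappa^n$. Only finitely many pairs $(\kappa,d)$ occur over a given ring. In particular, Betti numbers grow either polynomially or exponentially, which answers a question of Avramov. The proof also applies to noetherian local DG-rings with bounded cohomology. It is based on a real function which acts as a common denominator for all Poincar\'e series, and which satisfies inequalities of Lagrange interpolation type. As an application, we show that the cohomology of the loop space of a simply connected finite complex, with coefficients in any field, grows either polynomially or exponentially.
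\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

Rings and DG-rings are assumed to be commutative throughout. Let $(R,\m,k)$ be a noetherian local ring, and let $M$ be a finitely generated $R$-module. The ranks $\beta_n(M)$ of the terms of the minimal free resolution of $M$ are its Betti numbers, and $P_M(t)=\sum_n\beta_n(M)t^n$ is its Poincar\'e series. When the resolution is infinite, the first thing one wants to know is how fast it grows. The model answer is due to Gulliksen \cite{Gu} and Avramov \cite{Av1}:

\begin{thm*}
If $R$ is a complete intersection, then the Betti numbers of any finitely generated $R$-module are bounded by a polynomial. If it is not, then the Betti numbers of $k$ grow exponentially.
\end{thm*}

Avramov asked whether the Betti numbers of every module, over every local ring, grow either polynomially or exponentially. He also asked whether the curvature $\limsup_n\beta_n(M)^{1/n}$ is always a limit; see \cite{Av2} and \cite[Section 4.3]{Av3}. The known positive answers use special features of $R$ or of $M$, most often the rationality of $P_M$. By a theorem of Anick \cite{An}, Poincar\'e series need not be rational.

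We answer both questions in general. Write $u_n\asymp v_n$ if there is a constant $C>0$ such that $C^{-1}v_n\le u_n\le Cv_n$ for all large $n$. Recall that the codepth of $R$ is $\opn{edim}R-\opn{depth}R$.

\begin{thm}\label{thm:introRing}
Let $R$ be a noetherian local ring of codepth $c$. Let $M$ be a finitely generated $R$-module, or an object of $\Db(R)$, of infinite projective dimension. Then there are a real number $\kappa=\kappa(M)\ge1$ and an integer $d=d(M)\ge1$ such that
\[
\beta_n(M)\asymp n^{d-1}\kappa^n ,
\]
and such that $(1-\kappa t)^dP_M(t)$ has a finite positive limit as $t$ increases to $1/\kappa$. If $\kappa(M_1),\dots,\kappa(M_r)$ are distinct, then $d(M_1)+\dots+d(M_r)\le c$.
\end{thm}

Thus intermediate growth does not occur, the curvature is a limit, and over a fixed ring it takes only finitely many values. It also follows that an unbounded Betti sequence tends to infinity (compare \cite{Ra}). Bass numbers behave in the same way.

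We work in the setting of Shaul's paper \cite{Sh}, where torsion and completion were extended to DG-rings so that local algebra can be carried out over them. DG-rings enter the proof even when $R$ is a ring. In general $R$ cannot be cut down to an artinian ring by a regular sequence. We use instead the Koszul complex of $\m$, the first stage of the tower which computes derived completion. It is a DG-ring with finite dimensional cohomology. The argument then applies equally to DG-rings, whose codepth is defined in Section \ref{sec:koszul}.

\begin{thm}\label{thm:introDG}
Let $A$ be a noetherian local DG-ring with bounded cohomology, of codepth $c$. Let $M\in\Db(A)$ have infinitely many non-zero Betti numbers. Then the conclusions of Theorem \ref{thm:introRing} hold, with $\beta_n(M)$ replaced by $\beta_n(M)+\dots+\beta_{n+c}(M)$.
\end{thm}

Here is the idea of the proof. For $t>0$, give the weight $t^j$ to homological degree $j$. Let $\lambda(t)$ be the infimum, over minimal free complexes, of the ratio between the weighted length of the Koszul homology and the weighted rank. Then $\lambda P_M$ is bounded on the interval where $P_M$ converges, so the singularity of $P_M$ is controlled by the vanishing of $\lambda$. Now take $c+1$ complexes which are almost exact for $c+1$ different weights, and cut each of them in two. On average, the tensor product of the connecting morphisms is almost injective on Koszul homology. But it is zero there, because the complexes are minimal. The quantitative form of this argument says that $\lambda$ cannot vanish more than a polynomial of degree $c$ can.

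The argument uses only four formal properties of the derived category. These also hold for sheaves on a finite complex, and we obtain:

\begin{thm}\label{thm:introTop}
Let $k$ be a field, and let $X$ be a simply connected finite CW complex of dimension $s$. Let $F\to E\to X$ be a fibration such that $\HH^*(E;k)$ is finite dimensional; for instance, $F$ may be the loop space $\Omega X$. If $\HH^*(F;k)$ is infinite dimensional, then there are a real number $\kappa\ge1$ and an integer $1\le d\le\opn{cat}X$ such that
\[
\sum_{j=n}^{n+s}\dim_k\HH^j(F;k)\asymp n^{d-1}\kappa^n .
\]
For given $X$ and $k$, at most $\opn{cat}X$ values of $\kappa$ occur.
\end{thm}

Section 1 contains preliminaries on DG-rings. In Section 2 we isolate the four formal properties and define $\lambda$. The interpolation inequalities, which are the heart of the paper, are proved in Section 3. Section 4 describes Poincar\'e series near their radius of convergence, and Section 5 passes from the series to its coefficients. The three theorems above are deduced in Section 6.

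\subsection*{}
Let us indicate the earlier work that is closest to ours. The alternative between polynomial and exponential growth was known for rings with $\m^3=0$ \cite{Le}, for Golod and generalized Golod rings \cite{Pe,Su}, and for rings of small codepth \cite{Av2}. Modules of finite complete intersection dimension have polynomial growth \cite{AGP}. Polynomial growth over DG-algebras was studied recently in \cite{BL}. For loop spaces, the alternative over $\mathbb{Q}$ is a theorem of F\'elix, Halperin and Thomas \cite{FHT1}. In positive characteristic they proved that growth which is not polynomial is at least that of $C^{\sqrt n}$ for some $C>1$ \cite{FHT2}.

Several ideas in the proof have precedents. The tensor nilpotence of morphisms that vanish over the residue field goes back to Hopkins \cite{Ho}; see also \cite{AIN}. Gerko \cite{Ge} used the vanishing of a tensor product of minimal maps to bound the number of strongly Tor-independent modules over an artinian ring. Proposition \ref{prop:lagrange} may be viewed as an approximate version of his argument, in which distinct weights replace the Tor-independence hypothesis. Distinct degrees play a similar role in the freeness criterion of Adams and Margolis \cite{AM}. The definition of $\lambda$ was suggested by weighted $L^2$-Betti numbers \cite{DDJO}. To our knowledge, the interpolation inequalities are new.

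\section{Preliminaries}

\subsection{Series}

We denote by $\mathbb{N}((t))$ the set of Laurent series $\sum_{j\ge j_0}b_jt^j$ with non-negative integer coefficients, and by $\preceq$ the coefficientwise order. Such a series has a value in $[0,\infty]$ at each real $t>0$. It is \emph{supported in} a set if $b_j=0$ for all $j$ outside that set. All infinite sums below have non-negative terms, so they may be rearranged freely.

We shall use the Hardy--Littlewood--Karamata theorem \cite[Chapter XIII, Section 5]{Fe} in the following form. If $w_j\ge0$, if $d\ge1$ is an integer, and if $(1-x)^d\sum_{j\ge0}w_jx^j\to\gamma>0$ as $x\uparrow1$, then
\begin{equation}\label{eqn:karamata}
N^{-d}\sum_{j\le N}w_j\longrightarrow \gamma/d! \qquad (N\to\infty).
\end{equation}

\subsection{Betti numbers over local DG-rings}

As in \cite{Sh}, DG-rings are non-positive, and $\bar A=\HH^0(A)$. A DG-ring $A$ is noetherian local if $(\bar A,\bar\m,k)$ is a noetherian local ring and each $\HH^i(A)$ is a finitely generated $\bar A$-module. We fix such an $A$, and assume that $\HH(A)$ is bounded. We write $\HH_j$ for $\HH^{-j}$, and $\otimes$ for $\otimes^{\mathrm L}_A$.

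Let $\Dm(A)\subseteq\cat D(A)$ consist of the DG-modules $G$ such that each $\HH_j(G)$ is finitely generated and $\HH_j(G)=0$ for $j\ll0$. Those with bounded cohomology form $\Db(A)$. For $G\in\Dm(A)$, set
\[
\beta_j(G)=\dim_k\HH_j(k\otimes G),\qquad P_G(t)=\sum_j\beta_j(G)t^j .
\]
The category $\Dm(A)$ is closed under $\otimes$, and $P_{G\otimes G'}=P_GP_{G'}$ by the K\"unneth formula over $k$. If the homology of $G$ vanishes below degree $a$ and that of $G'$ vanishes below degree $a'$, then that of $G\otimes G'$ vanishes below degree $a+a'$, and
\begin{equation}\label{eqn:bottom}
\HH_{a+a'}(G\otimes G')\cong\HH_a(G)\otimes_{\bar A}\HH_{a'}(G').
\end{equation}
By Nakayama's lemma, the first non-zero homology and the first non-zero Betti number of $G$ therefore occur in the same degree.

When $A$ is a ring, the objects in the next lemma are the brutal truncations of a minimal free resolution.

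\begin{lem}\label{lem:trunc}
Let $G\in\Dm(A)$. There are objects $G_{\ge a}\in\Dm(A)$ for $a\in\mathbb{Z}$, equal to $G$ for $a\ll0$, and distinguished triangles
\[
A^{\oplus\beta_a(G)}[a]\to G_{\ge a}\to G_{\ge a+1}\to
\]
with the following properties. The homology of $G_{\ge a}$ vanishes below degree $a$, and the composite $G\to G_{\ge a}$ induces a bijection $\HH_j(k\otimes G)\to\HH_j(k\otimes G_{\ge a})$ for all $j\ge a$.
\end{lem}
\begin{proof}
Suppose that $G_{\ge a}$ has been constructed. By (\ref{eqn:bottom}), the module $\HH_a(G_{\ge a})$ is minimally generated by $\beta_a(G)$ elements. These define a morphism $u:A^{\oplus\beta_a(G)}[a]\to G_{\ge a}$. Let $G_{\ge a+1}$ be its cone. The map $\HH_a(u)$ is surjective and $\HH_a(k\otimes u)$ is bijective, so both properties follow from the long exact sequences.
\end{proof}

\subsection{Koszul DG-rings and nilpotence}\label{sec:koszul}

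We define inductively what it means for $K\in\cat D(A)$ to have a \emph{$k$-filtration of length $n$}. For $n=0$ it means that $K=0$. For $n>0$ it means that there is a distinguished triangle $K'\to K\to V\to$, where $K'$ has a $k$-filtration of length $n-1$ and $V$ is a finite direct sum of shifts of $k$.

\begin{lem}\label{lem:nil}
Suppose that $K$ has a $k$-filtration of length $n$. Let $\theta_1,\dots,\theta_n$ be morphisms in $\cat D(A)$ with $k\otimes\theta_i=0$ for all $i$. Then $K\otimes\theta_1\otimes\dots\otimes\theta_n=0$.
\end{lem}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Write $\theta_1:U\to W$ and $\Theta=\theta_2\otimes\dots\otimes\theta_n$. Since $V\otimes\theta_1=0$, the morphism $K\otimes\theta_1$ factors through $K'\otimes W$. Hence $K\otimes\theta_1\otimes\Theta$ factors through the morphism $K'\otimes W\otimes\Theta$, which is zero by induction.
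\end{proof}

Let $\bx=(x_1,\dots,x_e)$ be a sequence in $A^0$ whose image minimally generates $\bar\m$, and let $K(\bx)$ be the Koszul complex of $A$ on $\bx$. This is a DG-ring with $\HH_0(K(\bx))=k$, so its homology is a finite dimensional $k$-vector space. We call
\[
c=\sup\{j\mid \HH_j(K(\bx))\ne0\}
\]
the \emph{codepth} of $A$. For a ring this equals $e-\opn{depth}A$, by depth sensitivity of the Koszul complex. The standard truncations give $K(\bx)$ a $k$-filtration of length $c+1$.

\section{Betti categories and the function $\lambda$}

\begin{dfn}\label{dfn:betti}
Let $s,c\ge0$ be integers, and let $\eps=\pm1$. A \emph{Betti category of type $(s,c,\eps)$} is a symmetric monoidal category $(\cat C,\otimes,\one)$ with the following data:
\begin{itemize}
\item functors $\T_m$, $m\in\mathbb{Z}$, from $\cat C$ to the modules of finite length over some ring;
\item for each isomorphism class $G$, a series $P_G(t)=\sum_j\beta_j(G)t^j\in\mathbb{N}((t))$;
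\item for each object $G$ and each $a\in\mathbb{Z}$, a morphism $\theta_{G,a}:G^+_a\to G^-_a$.
\end{itemize}
We write $h_m(G)$ for the length of $\T_m(G)$, and set $h_G(t)=\sum_mh_m(G)t^m$. The axioms are these.
\begin{enumerate}
\item[(B1)] $P_\one=1$, \ $P_{G\otimes G'}=P_GP_{G'}$, \ and \ $h_{G\otimes G'}\preceq h_GP_{G'}$.
\item[(B2)] The series $h_\one$ is supported in $[0,s]$. If $\beta_j(G)=0$ for all $j<a$, then $h_a(G)\ge\beta_a(G)$.
\item[(B3)] One has
\[
P_{G^+_a}=\sum_{j\ge a}\beta_j(G)t^j,\qquad P_{G^-_a}=t^{\eps}\sum_{j<a}\beta_j(G)t^j .
\]
For every object $E$ and every $m$, the morphism $E\otimes\theta_{G,a}$ induces the middle map of an exact sequence
\[
\T_m(E\otimes G)\to\T_m(E\otimes G^+_a)\to\T_m(E\otimes G^-_a)\to\T_{m-\eps}(E\otimes G).
\]
\item[(B4)] Each $\T_m$ sends a tensor product of $c+1$ morphisms of the form $\theta_{G,a}$ to the zero map.
\end{enumerate}
An object $M$ is \emph{bounded} if $h_M$ is a Laurent polynomial. We denote the radius of convergence of $P_M$ by $\rho_M$.
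\end{dfn}

The sign $\eps$ is $1$ for DG-rings and $-1$ for spaces. In both cases $P_{G_a^-}$ is supported in degrees $\le a$. Note also that $h_G\preceq h_\one P_G$.

\begin{prop}\label{prop:DGisBetti}
Let $A$ be a noetherian local DG-ring with bounded cohomology. Let $K\in\cat D(A)$ have a $k$-filtration of length $c+1$, and suppose that its homology is concentrated in degrees $0,\dots,s$, with $\HH_0(K)\ne0$. Then $\Dm(A)$, with $\T_m(G)=\HH_m(K\otimes G)$, is a Betti category of type $(s,c,1)$.
\end{prop}
\begin{proof}
The triangles of Lemma \ref{lem:trunc} give
\[
h_m(G\otimes G'_{\ge a})\le\beta_a(G')\,h_{m-a}(G)+h_m(G\otimes G'_{\ge a+1}).
\]
For fixed $m$, the last term vanishes when $a$ is large. Summing over $a$ gives the inequality in (B1). The case $G=A$ shows that the values of $\T_m$ have finite length. If $\beta_j(G)=0$ for $j<a$, then $\T_a(G)=\HH_0(K)\otimes_{\bar A}\HH_a(G)$ by (\ref{eqn:bottom}). This module surjects onto $k\otimes_{\bar A}\HH_a(G)$, which proves (B2).

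Set $G^+_a=G_{\ge a}$, and choose a distinguished triangle
\[
G\to G^+_a\xrightarrow{\ \theta_{G,a}\ }G^-_a\to G[1].
\]
By Lemma \ref{lem:trunc}, the map $\HH(k\otimes G)\to\HH(k\otimes G_a^+)$ is the projection onto the part of degree $\ge a$. This proves (B3). It also shows that $k\otimes\theta_{G,a}$ is zero on homology. It is therefore zero in $\cat D(k)$, and hence in $\cat D(A)$. Now (B4) follows from Lemma \ref{lem:nil}.
\end{proof}

From here to the end of Section 5 we fix a Betti category of type $(s,c,\eps)$.

\begin{lem}\label{lem:tails}
Let $M$ be a bounded object, and write $\beta_j=\beta_j(M)$. Then $\rho_M>0$. For all large $a$, the series $h_{M_a^+}$ is supported in $[a,a+s]$, and
\[
h_{M^+_a}(1)\le h_\one(1)\,(\beta_a+\dots+\beta_{a+s}).
\]
\end{lem}
\begin{proof}
Take $a$ so large that $h_m(M)=0$ for $m\ge a$. By (B3), we have $h_m(M_a^+)\le h_m(M_a^-)$ for $m\ge a$. The series $h_{M^-_a}\preceq h_\one P_{M_a^-}$ is supported in degrees $\le a+s$, and $h_{M_a^+}\preceq h_\one P_{M_a^+}$ is supported in degrees $\ge a$. This gives the support of $h_{M_a^+}$, and the bound on $h_{M_a^+}(1)$ follows. Finally, by (B2),
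\[
\beta_a\le h_a(M_a^+)\le h_a(M_a^-)\le h_\one(1)\max(\beta_{a-1},\dots,\beta_{a-s-1}).
\]
So the $\beta_a$ grow at most exponentially.
\end{proof}

\begin{dfn}
For a real number $t>0$, let
\[
\lambda(t)=\inf\left\{\frac{h_G(t)}{P_G(t)}\ \middle|\ G\in\cat C,\ 0<P_G(t)<\infty\right\}.
\]
\end{dfn}

Taking $G=\one$ shows that $\lambda(t)$ is finite. By definition,
\begin{equation}\label{eqn:lambda}
\lambda(t)P_G(t)\le h_G(t)\qquad\text{whenever } P_G(t)<\infty .
\end{equation}

\begin{exa}
Let $R$ be a local ring of embedding dimension $e$, and let $K=K(\bx)$. For any $G$ we have $(1+t)^eP_G=h_{G\otimes k}\preceq h_GP_k$. Together with (\ref{eqn:lambda}) for $G=k$, this gives
\[
\lambda(t)=(1+t)^e/P_k(t)\qquad(0<t<\rho_k).
\]
For a complete intersection the right hand side is $(1-t^2)^c$, the familiar common denominator of all Poincar\'e series. The point of the definition of $\lambda$ is that it makes sense beyond $\rho_k$, where $P_k$ diverges.
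\end{exa}

\section{The interpolation inequalities}

We begin with two geometric summations.

\begin{lem}\label{lem:geom}
Let $G$ be an object, and let $t,u>0$. Then
\begin{align*}
\sum_{a\in\mathbb{Z}}(t/u)^aP_{G_a^+}(u)&=\frac{t\,P_G(t)}{t-u} &&\text{if } u<t,\\
\sum_{a\in\mathbb{Z}}(t/u)^aP_{G_a^-}(u)&=u^{\eps}\,\frac{t\,P_G(t)}{u-t} &&\text{if } u>t.
\end{align*}
\end{lem}
\begin{proof}
The coefficient of $\beta_j(G)$ in the first sum is $u^j\sum_{a\le j}(t/u)^a=t^{j+1}/(t-u)$. In the second sum it is $u^{\eps+j}\sum_{a>j}(t/u)^a=u^\eps t^{j+1}/(u-t)$.
\end{proof}

The two inequalities of this section come from the same construction. Fix an object $M$, real numbers
\[
0<t_1<\dots<t_n<\rho_M,
\]
and objects $G_1,\dots,G_n$ such that each $p_j=P_{G_j}(t_j)$ is finite and non-zero. For $\ba=(a_1,\dots,a_n)\in\mathbb{Z}^n$, write $|\ba|=\sum a_j$ and $\bt^{\ba}=\prod t_j^{a_j}$, and abbreviate $(G_j)^{\pm}_{a_j}$ to $G_j^\pm$. For $0\le i\le n$, set
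\[
Y_i(\ba)=M\otimes G_1^-\otimes\dots\otimes G_i^-\otimes G_{i+1}^+\otimes\dots\otimes G_n^+ .
\]
The morphisms $\theta_{G_i,a_i}$ induce a chain
\[
Y_0(\ba)\to Y_1(\ba)\to\dots\to Y_n(\ba),
\]
whose composite is $M\otimes\theta_{G_1,a_1}\otimes\dots\otimes\theta_{G_n,a_n}$. Let $z_m(\ba)$ be the length of the kernel of the map which this composite induces on $\T_{|\ba|+m}$.

\begin{lem}\label{lem:kernel}
For every $m\in\mathbb{Z}$,
\[
\sum_{\ba\in\mathbb{Z}^n}\bt^{\ba}z_m(\ba)\ \le\ \sum_{i=1}^n t_i^{\eps(i-1)-m}\,h_{G_i}(t_i)\,P_M(t_i)\prod_{j\ne i}\frac{t_jp_j}{|t_i-t_j|}.
\]
\end{lem}
\begin{proof}
Let
\[
Z_i(\ba)=M\otimes G_1^-\otimes\dots\otimes G_{i-1}^-\otimes G_i\otimes G_{i+1}^+\otimes\dots\otimes G_n^+ .
\]
By (B3), the kernel of the $i$-th map of the chain on $\T_{|\ba|+m}$ has length at most $h_{|\ba|+m}(Z_i(\ba))$. The length of the kernel of a composite is at most the sum of the lengths of the kernels. Hence
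\[
z_m(\ba)\le\sum_{i=1}^nh_{|\ba|+m}(Z_i(\ba)).
\]
Fix $i$. The object $Z_i(\ba)$ does not depend on $a_i$, so summing over $a_i$ alone gives
\[
\sum_{a_i\in\mathbb{Z}}\bt^{\ba}h_{|\ba|+m}(Z_i(\ba))=t_i^{-m}\,h_{Z_i(\ba)}(t_i)\prod_{j\ne i}(t_j/t_i)^{a_j}.
\]
By (B1),
\[
h_{Z_i(\ba)}(t_i)\le h_{G_i}(t_i)\,P_M(t_i)\prod_{j<i}P_{G_j^-}(t_i)\prod_{j>i}P_{G_j^+}(t_i).
\]
We have $t_j<t_i$ in the first product and $t_j>t_i$ in the second. So Lemma \ref{lem:geom}, with $u=t_i$, computes the sum over each remaining $a_j$. The result is the $i$-th term in the statement.
\end{proof}

\begin{prop}\label{prop:lagrange}
For any real numbers $0<t_1<\dots<t_{c+1}$,
\[
1\le\sum_{i=1}^{c+1}t_i^{\eps(i-1)}\,\lambda(t_i)\prod_{j\ne i}\frac{t_j}{|t_i-t_j|}.
\]
In particular, $\lambda$ has at most $c$ zeros.
\end{prop}
\begin{proof}
Take $M=\one$ and $n=c+1$ in the construction above. By (B4), the composite $Y_0(\ba)\to Y_n(\ba)$ is zero on $\T_{|\ba|}$. The Betti numbers of $Y_0(\ba)$ vanish below degree $|\ba|$, so (B2) gives
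\[
z_0(\ba)=h_{|\ba|}(Y_0(\ba))\ge\prod_j\beta_{a_j}(G_j).
\]
Therefore $\sum_{\ba}\bt^{\ba}z_0(\ba)\ge p_1\cdots p_n$. Apply Lemma \ref{lem:kernel} with $m=0$, and divide by $p_1\cdots p_n$. This gives the asserted inequality with $h_{G_i}(t_i)/P_{G_i}(t_i)$ in place of $\lambda(t_i)$. Now take the infimum over each $G_i$.
\end{proof}

\begin{rem}
Up to the factors $t_i^{\eps(i-1)}$, this is the inequality that Lagrange's formula gives for the absolute value of a polynomial of degree $\le c$ with constant term $1$. It already excludes intermediate growth. Indeed, let $M$ be bounded with $\rho_M=1$, and use the points $1-j/N$, $1\le j\le c+1$. At one of them, $\lambda$ is at least a constant times $N^{-c}$. By (\ref{eqn:lambda}) we get $P_M(1-(c+1)/N)=O(N^c)$, and so $\beta_N(M)=O(N^c)$.
\end{rem}

The second inequality is of the kind satisfied by the absolute value of a function whose $n$-th divided differences are bounded. Note that the factor $t_i^{\eps(i-1)}$ equals $1$ when $i=1$; this will be important.

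\begin{prop}\label{prop:divided}
Let $J\subset(0,\infty)$ be a compact interval, and let $n,r\ge0$ be integers. There is a constant $C$, depending only on $J$, $n$ and $r$, with the following property. Let $M$ be an object such that $h_M$ is supported in $[b,b+r]$ for some integer $b$, and set
\[
f(t)=t^{-b}\lambda(t)P_M(t)\qquad(0<t<\rho_M).
\]
Then, for all $t_0<t_1<\dots<t_n<\rho_M$ in $J$,
\[
\frac{f(t_0)}{\prod_{j=1}^n(t_j-t_0)}\ \le\ \sum_{i=1}^n\frac{t_i^{\eps(i-1)}f(t_i)}{\prod_{0\le j\le n,\ j\ne i}|t_i-t_j|}\ +\ C\,h_M(1).
\]
\end{prop}
\begin{proof}
For $n=0$ this follows from (\ref{eqn:lambda}). For $n\ge1$ we use the construction above. Clearly
\[
h_{|\ba|+m}(Y_0(\ba))\le z_m(\ba)+h_{|\ba|+m}(Y_n(\ba)).
\]
Multiply by $t_0^{m-b}\bt^{\ba}$, sum over all $m\ge b$ and $\ba\in\mathbb{Z}^n$, and divide by $\prod_jt_jp_j$. We estimate the three resulting terms.

By (B1), the series $h_{Y_0(\ba)}$ is supported in degrees $\ge|\ba|+b$. So the sum on the left equals
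\[
t_0^{-b}\sum_{\ba}h_{Y_0(\ba)}(t_0)\prod_j(t_j/t_0)^{a_j}.
\]
By (\ref{eqn:lambda}), we have $h_{Y_0(\ba)}(t_0)\ge\lambda(t_0)P_M(t_0)\prod_jP_{G_j^+}(t_0)$. By Lemma \ref{lem:geom}, the left hand side, after division, is at least $f(t_0)/\prod_j(t_j-t_0)$.

Next, $\sum_{m\ge b}t_0^{m-b}t_i^{-m}=t_i^{1-b}/(t_i-t_0)$. By Lemma \ref{lem:kernel}, the term coming from $z_m(\ba)$ is, after division, at most
\[
\sum_{i=1}^n\frac{t_i^{\eps(i-1)}\,t_i^{-b}P_M(t_i)}{\prod_{0\le j\le n,\ j\ne i}|t_i-t_j|}\cdot\frac{h_{G_i}(t_i)}{P_{G_i}(t_i)} .
\]

Finally, $h_{Y_n(\ba)}\preceq h_M\prod_jP_{G_j^-}$, and $P_{G_j^-}$ is supported in degrees $\le a_j$. Hence
\[
h_{|\ba|+m}(Y_n(\ba))\le\sum_{v\in\mathbb{N}^n}h_{m+|v|}(M)\prod_j\beta_{a_j-v_j-\eps}(G_j).
\]
The last term is therefore, after division, at most
\[
\sum_{m\ge b}\ \sum_{v\in\mathbb{N}^n}h_{m+|v|}(M)\,t_0^{m-b}\prod_jt_j^{v_j+\eps-1}.
\]
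Only pairs $(m,v)$ with $(m-b)+|v|\le r$ contribute. So this is at most $C\,h_M(1)$, where $C$ depends only on $J$, $n$ and $r$. It remains to take the infimum over each $G_i$.
\end{proof}

\section{Poincar\'e series at the radius of convergence}

We first show that the functions $\lambda P_M$ vanish to integral order.

\begin{prop}\label{prop:order}
Let $M$ be a bounded object with $P_M\ne0$, and let $\rho$ be a real number with $0<\rho\le\rho_M$. There is an integer $\nu\ge0$ such that $\lambda(t)P_M(t)/(\rho-t)^\nu$ has a finite positive limit as $t\uparrow\rho$.
\end{prop}
\begin{proof}
Let $f$ be as in Proposition \ref{prop:divided}. We consider it on $[\rho/2,\rho)$, where it is bounded by (\ref{eqn:lambda}).

Suppose that $f(t)=O((\rho-t)^{c+1})$. Since $P_M$ is bounded below by a positive constant on our interval, we also have $\lambda(t)=O((\rho-t)^{c+1})$. Proposition \ref{prop:lagrange} at the points $\rho-j\delta$, $1\le j\le c+1$, then gives $1\le O(\delta)$ as $\delta\to0$, which is absurd. So there is a largest integer $\nu\ge0$ for which
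\[
g(t)=f(t)/(\rho-t)^\nu
\]
is bounded on $[\rho/2,\rho)$.

Fix $t_0<t_1$ in this interval. Apply Proposition \ref{prop:divided} with $J=[\rho/2,\rho]$ and $n=\nu+1$, the other $\nu$ points being $\rho-\nu\delta,\dots,\rho-\delta$. Each of these other points contributes $O(\delta^\nu/\delta^{\nu-1})$. Letting $\delta\to0$, we obtain
\[
g(t_0)\le g(t_1)+C'(t_1-t_0),
\]
with $C'$ independent of $t_0$ and $t_1$. Thus $g(t)+C't$ is non-decreasing and bounded, so $g$ has a finite limit at $\rho$. If this limit were zero, letting $t_1\uparrow\rho$ would give $g(t_0)\le C'(\rho-t_0)$. This contradicts the maximality of $\nu$.
\end{proof}

For $\rho>0$, let $\omega(\rho)$ be the integer $\nu$ of Proposition \ref{prop:order} for $M=\one$. It is the order of vanishing of $\lambda$ at $\rho$ from the left.

\begin{cor}\label{cor:sum}
One has $\sum_{\rho>0}\omega(\rho)\le c$.
\end{cor}
\begin{proof}
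Otherwise there are distinct $\rho_1,\dots,\rho_r$ and integers $1\le n_l\le\omega(\rho_l)$ with $\sum_l n_l=c+1$. Apply Proposition \ref{prop:lagrange} to the points $\rho_l-j\delta$, $1\le j\le n_l$. Each term attached to $\rho_l$ is $O(\delta^{n_l}/\delta^{n_l-1})$, so we get a contradiction as $\delta\to0$.
\end{proof}

Now fix a bounded object $M$ with infinitely many non-zero Betti numbers. These are integers, so by Lemma \ref{lem:tails} the radius $\rho=\rho_M$ satisfies $0<\rho\le1$. Put $\omega=\omega(\rho)$, and set
\[
w_j=\beta_j(M)\rho^j,\qquad W_a=w_a+\dots+w_{a+s},\qquad Q_a(x)=\sum_{j\ge0}w_{a+j}x^j .
\]
The next lemma applies Proposition \ref{prop:divided} to all the objects $M_a^+$ at once.

\begin{lem}\label{lem:uniform}
There are constants $C>0$ and $0<y_*\le1/2$ such that
\[
y^{\omega-n}Q_a(1-y)\le C\left(\frac{\delta^{\omega-n+1}\,Q_a(1-\delta)}{y}+W_a\right)
\]
for all large $a$, all integers $0\le n\le\omega$, all $0<y\le y_*$ and all $0<\delta\le y/(2\omega+1)$.
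\end{lem}
\begin{proof}
Choose $y_*\le 1/2$ such that $\lambda(\rho(1-y))/y^\omega$ lies between two positive constants for $0<y\le y_*$. By Lemma \ref{lem:tails}, for large $a$ we may apply Proposition \ref{prop:divided} to $M_a^+$, with $b=a$, $r=s$ and $J=[\rho/2,\rho]$. For this object,
\[
\rho^af(t)=\lambda(t)\,Q_a(t/\rho),
\]
and $\rho^ah_{M_a^+}(1)$ is at most a constant times $W_a$. Use the points
\[
t_0=\rho(1-y),\qquad t_i=\rho\bigl(1-(n+1-i)\delta\bigr)\quad(1\le i\le n).
\]
For $i\ge1$ we have $\rho y/2\le t_i-t_0\le\rho y$, $\lambda(t_i)=O(\delta^\omega)$ and $Q_a(t_i/\rho)\le Q_a(1-\delta)$. The points $t_1,\dots,t_n$ are at mutual distance at least $\rho\delta$. Substituting these bounds gives the result.
\end{proof}

\begin{thm}\label{thm:pole}
There is an integer $d$ with $1\le d\le\omega(\rho)$ such that $(1-t/\rho)^dP_M(t)$ has a finite positive limit as $t\uparrow\rho$.
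\end{thm}
\begin{proof}
Apply Proposition \ref{prop:order} to $M$ and to $\one$, and divide. We obtain such a limit for the integer $d=\omega-\nu\le\omega$. Since $P_M$ is bounded below by a positive constant near $\rho$, we have $d\ge0$.

Suppose that $d=0$. Then $Q_a(1)=\sum_{j\ge a}w_j$ is finite. In Lemma \ref{lem:uniform} take $n=\omega$, let $\delta\to0$, and then let $y\to0$. For all large $a$ we get
\[
Q_a(1)\le CW_a=C\bigl(Q_a(1)-Q_{a+s+1}(1)\bigr).
\]
So $Q_{a+s+1}(1)\le(1-1/C)Q_a(1)$, and the $w_j$ decay exponentially. This is impossible, because $\sum w_jx^j$ has radius of convergence $1$.
\end{proof}

\section{From the series to its coefficients}

We keep the notation $M,\rho,\omega,d,w_j,W_a,Q_a$ of the previous section. For $a\ge2$ we have $(1-1/a)^{-a}\le4$, so Theorem \ref{thm:pole} gives
\[
Q_a(1-1/a)\le4\sum_jw_j(1-1/a)^j=O(a^d).
\]
Take $\delta=1/a$ in Lemma \ref{lem:uniform}, with $n=\omega-1$ and with $n=\omega$; recall that $\omega\ge d\ge1$. We find a constant $C_0$ such that, for all large $a$ and all $(2\omega+1)/a\le y\le y_*$,
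\begin{align}
y\,Q_a(1-y)&\le C_0\left(a^{d-2}/y+W_a\right),\label{eqn:first}\\
Q_a(1-y)&\le C_0\left(a^{d-1}/y+W_a\right).\label{eqn:second}
\end{align}
Moreover, $(1-y)^j\ge1/4$ when $0<y\le1/2$ and $0\le j\le1/y$. Hence
\begin{equation}\label{eqn:window}
\sum_{0\le j\le1/y}w_{a+j}\le4\,Q_a(1-y).
\end{equation}

\begin{prop}\label{prop:lower}
One has $\liminf_{a\to\infty}W_a/a^{d-1}>0$.
\end{prop}
\begin{proof}
By Theorem \ref{thm:pole} and (\ref{eqn:karamata}), there is $\gamma>0$ such that $N^{-d}\sum_{j\le N}w_j\to\gamma$. Fix a number $\sigma\ge2\omega+1$ with $C_0/\sigma\le\gamma/8$, and put $y=\sigma/a$. By (\ref{eqn:window}),
\[
\liminf_{a\to\infty}\frac{y\,Q_a(1-y)}{a^{d-1}}\ \ge\ \frac{\sigma\gamma}{4}\bigl((1+1/\sigma)^d-1\bigr)\ \ge\ \frac{\gamma}{4}.
\]
On the other hand, (\ref{eqn:first}) gives $y\,Q_a(1-y)/a^{d-1}\le\gamma/8+C_0W_a/a^{d-1}$.
\end{proof}

For the upper bound we need to know that the $w_j$ cannot decay quickly.

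\begin{lem}\label{lem:backward}
Let $x>1$ satisfy $\lambda(\rho x)>0$. There is a constant $C_1$ such that
\[
w_j\le C_1\left(x^{a-j}W_a+1\right)
\]
for all large $a$ and all $0\le j<a$.
\end{lem}
\begin{proof}
Put $t=\rho x$. Since $P_{M_a^-}$ is a Laurent polynomial, (\ref{eqn:lambda}) and (B3) give
\[
\lambda(t)\,t^\eps\,w_jx^j\le\lambda(t)P_{M_a^-}(t)\le h_{M_a^-}(t)\le h_{M_a^+}(t)+t^\eps h_M(t).
\]
By Lemma \ref{lem:tails}, $h_{M_a^+}(t)$ is at most a constant times $x^aW_a$. Divide by $\lambda(t)t^\eps x^j$.
\end{proof}

\begin{prop}\label{prop:upper}
One has $W_a=O(a^{d-1})$.
\end{prop}
\begin{proof}
Fix an integer $L\ge1/y_*$ with $L-s\ge16C_0(s+1)$. For large $a$, (\ref{eqn:second}) and (\ref{eqn:window}) with $y=1/L$ give
\[
\sum_{j=1}^{L-s}W_{a+j}\le(s+1)\sum_{j=0}^Lw_{a+j}\le4C_0(s+1)\left(La^{d-1}+W_a\right).
\]
So there is $a'$ with $a<a'\le a+L$ and $W_{a'}\le\frac14(La^{d-1}+W_a)$. Repeating this $m$ times, we find $a''$ with $a+m\le a''\le a+mL$ and
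\[
W_{a''}\le4^{-m}W_a+L(a+mL)^{d-1}.
\]
By Proposition \ref{prop:lagrange}, we can choose $x$ with $1<x<2^{1/L}$ and $\lambda(\rho x)>0$. Let $C_1$ be the constant of Lemma \ref{lem:backward}. Fix $m>s$ such that $(s+1)C_12^{-m}\le1/2$. Applying that lemma at $a''$, with $j=a,\dots,a+s$, we obtain
\[
W_a\le(s+1)C_1\left(2^mW_{a''}+1\right)\le\tfrac12W_a+(s+1)C_1\left(2^mL(a+mL)^{d-1}+1\right).
\]
As $m$ and $L$ do not depend on $a$, the claim follows.
\end{proof}

Theorem \ref{thm:pole}, Corollary \ref{cor:sum}, and Propositions \ref{prop:lower} and \ref{prop:upper} together give the general form of our result.

\begin{thm}\label{thm:main}
In a Betti category of type $(s,c,\eps)$, let $M$ be a bounded object with infinitely many non-zero Betti numbers. Then $\kappa(M)=1/\rho_M$ is a real number $\ge1$, and there is an integer $d(M)\ge1$ such that the following hold, where $\kappa=\kappa(M)$ and $d=d(M)$.
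\begin{enumerate}
\item $(1-\kappa t)^dP_M(t)$ has a finite positive limit as $t\uparrow1/\kappa$.
\item $\beta_n(M)+\dots+\beta_{n+s}(M)\asymp n^{d-1}\kappa^n$.
\item If $M_1,\dots,M_r$ are such objects and $\kappa(M_1),\dots,\kappa(M_r)$ are distinct, then $d(M_1)+\dots+d(M_r)\le c$.
\end{enumerate}
\end{thm}

\section{Applications}

\subsection{Local DG-rings}

\begin{proof}[Proof of Theorem \ref{thm:introDG}]
By Proposition \ref{prop:DGisBetti} with $K=K(\bx)$, the category $\Dm(A)$ is a Betti category of type $(c,c,1)$. If $M\in\Db(A)$, then $K(\bx)\otimes M$ has bounded homology, so $M$ is a bounded object. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{exa}
Let $A$ be the exterior algebra over $k$ on one generator of degree $-1$, with zero differential. Then $P_k(t)=1/(1-t^2)$. So over DG-rings one does have to add up consecutive Betti numbers.

Now take instead the exterior algebra on generators of degrees $-1,-3,-5,\dots$. This is a noetherian local DG-ring with unbounded cohomology, and $P_k(t)=\prod_{i\ge1}(1-t^{2i})^{-1}$. The number $\beta_{2n}(k)$ is the number of partitions of $n$, which has intermediate growth. So the boundedness of $\HH(A)$ cannot be dropped.
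\end{exa}

\subsection{Local rings}

To get an estimate for each individual Betti number over a ring, we use the following lemma. It is a form of a familiar Artin--Rees argument.

\begin{lem}\label{lem:ratio}
Let $(R,\m,k)$ be a noetherian local ring. There is a constant $C$ such that, for every $M\in\Db(R)$, one has $\beta_n(M)\le C\beta_{n-1}(M)$ for all large $n$.
\end{lem}
\begin{proof}
Write $\bx^q=(x_1^q,\dots,x_e^q)$. Since $R$ is noetherian, the sequence $\bx$ is weakly proregular \cite[Section 4]{PSY}. This means that for each $q$ there is $q'\ge q$ such that $K(\bx^{q'})\to K(\bx^q)$ is zero on $\HH_j$ for all $j\ge1$.

Compose $e$ such maps, ending in $K(\bx)$, to get $K(\bx^q)\to K(\bx)$. A morphism between complexes with homology in degrees $\ge j$ which is zero on $\HH_j$ lifts to the truncation $\tau_{\ge j+1}$ of its target. Applying this for $j=1,\dots,e$, we see that $\tau_{\ge1}K(\bx^q)\to K(\bx)$ factors through $\tau_{\ge e+1}K(\bx)=0$. Hence, with $\q=(\bx^q)$, the surjection $R/\q\to k$ factors through $K(\bx)$ in $\cat D(R)$.

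It follows that $\opn{Tor}_n^R(R/\q,M)\to\opn{Tor}_n^R(k,M)$ factors through $\HH_n(K(\bx)\otimes M)$, which vanishes for large $n$. For such $n$, the module $\opn{Tor}^R_n(k,M)$ embeds in $\opn{Tor}^R_{n-1}(\m/\q,M)$. The length of the latter is at most $\opn{length}(\m/\q)\,\beta_{n-1}(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:introRing}]
By Lemma \ref{lem:ratio}, we have $\beta_n(M)\asymp\beta_n(M)+\dots+\beta_{n+c}(M)$. So the result follows from Theorem \ref{thm:introDG}.
\end{proof}

\begin{cor}
Let $R$ be a noetherian local ring of codepth $c$, and let $M\in\Db(R)$ have infinite injective dimension. Then there are a real number $\kappa\ge1$ and an integer $1\le d\le c$ such that
\[
\dim_k\opn{Ext}^n_R(k,M)\asymp n^{d-1}\kappa^n .
\]
At most $c$ values of $\kappa$ occur over $R$.
\end{cor}
\begin{proof}
Completion changes neither the Bass numbers nor the codepth. So we may assume that $R$ has a normalized dualizing complex $D$. The Bass numbers of $M$ are then the Betti numbers of $\mathrm{R}\opn{Hom}_R(M,D)\in\Db(R)$.
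\end{proof}

\begin{rem}
The bound $\sum d(M_i)\le c$ is attained by the residue field of a singular complete intersection. If $\m^{l+1}=0$, we may take $K=R$ in Proposition \ref{prop:DGisBetti}, and we get $\sum d(M_i)\le l$ as well. This bound is also attained, with arbitrarily prescribed multiplicities. Let $R$ be the tensor product over $k$ of $l$ local algebras with square zero maximal ideals, of embedding dimensions $e_1,\dots,e_l\ge1$. For each subset $S\subseteq\{1,\dots,l\}$, the tensor product of the factors outside $S$ is an $R$-module with Poincar\'e series $\prod_{i\in S}(1-e_it)^{-1}$.

Theorem \ref{thm:introRing} does not assert that $\beta_n(M)/(n^{d-1}\kappa^n)$ converges, nor that the Betti numbers are eventually monotone.
\end{rem}

\subsection{Fibres of maps to finite complexes}

Recall that $\opn{cat}X$ is the least $c$ such that $X$ is covered by $c+1$ open sets whose inclusions in $X$ are null-homotopic. It is finite when $X$ is a finite connected complex.

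\begin{prop}\label{prop:sheaves}
Let $k$ be a field, and let $X$ be a simply connected finite CW complex. Let $\cat C$ be the full subcategory of the bounded below derived category of sheaves of $k$-vector spaces on $X$, consisting of the complexes $G$ whose cohomology sheaves $\mathcal{H}^j(G)$ are constant of finite rank. Let $\beta_j(G)$ be the rank of $\mathcal{H}^j(G)$, and let $\T_m(G)$ be the hypercohomology $\mathbb{H}^m(X;G)$. Then $\cat C$ is a Betti category of type $(\dim X,\opn{cat}X,-1)$.
\end{prop}
\begin{proof}
By the K\"unneth formula, $\cat C$ is closed under $\otimes_k$ and Poincar\'e series are multiplicative. The standard truncations give triangles
\[
k_X^{\oplus\beta_a(G')}[-a]\to\tau^{\ge a}G'\to\tau^{\ge a+1}G'\to ,
\]
and for fixed $m$ we have $\T_m(G\otimes\tau^{\ge a}G')=0$ when $a$ is large. As in Proposition \ref{prop:DGisBetti}, this gives the inequality in (B1) and the finite dimensionality of $\T_m(G)$. We have $\T_m(k_X)=\HH^m(X;k)$. If the cohomology sheaves of $G$ vanish below degree $a$, then $\T_a(G)=\HH^0(X;\mathcal{H}^a(G))$. This proves (B2). Let $\theta_{G,a}$ be the connecting morphism
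\[
G_a^+=\tau^{\ge a}G\longrightarrow(\tau^{<a}G)[1]=G_a^- .
\]
Then (B3) holds with $\eps=-1$.

For (B4), let $c=\opn{cat}X$, and let $U_1,\dots,U_{c+1}$ be an open cover as in its definition. A bounded below complex on $U_i\times[0,1]$ with constant cohomology sheaves is pulled back from $U_i$ \cite[Proposition 2.7.8]{KS}. Applying this to a null-homotopy, we see that for $G\in\cat C$ the complex $G|_{U_i}$ is pulled back from a point. It is therefore the direct sum of its shifted cohomology sheaves, so $\theta_{G,a}|_{U_i}=0$. Let $Z_i=X\setminus U_i$. By the exact sequence $0\to k_{U_i}\to k_X\to k_{Z_i}\to0$, the morphism $\theta_{G,a}$ factors through $k_{Z_i}\otimes G_a^+$. Use the $i$-th of these factorizations for the $i$-th factor of a tensor product of $c+1$ such morphisms. Since $Z_1\cap\dots\cap Z_{c+1}$ is empty, the tensor product factors through the zero object.
\end{proof}

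\begin{proof}[Proof of Theorem \ref{thm:introTop}]
Let $\pi:E\to X$ be the fibration. Let $M$ be the complex of sheaves associated to the presheaf of singular cochains $U\mapsto C^*(\pi^{-1}U;k)$, that is, the complex whose hypercohomology spectral sequence is the Leray--Serre spectral sequence of $\pi$. Its hypercohomology is $\HH^*(E;k)$. As $X$ is simply connected, its cohomology sheaves are constant, with stalks $\HH^j(F;k)$. These stalks are finite dimensional, by induction on $j$ in the spectral sequence. So $M$ is a bounded object of the Betti category of Proposition \ref{prop:sheaves}, with $\beta_j(M)=\dim_k\HH^j(F;k)$. The result follows from Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{DDJO}

\bibitem[AM]{AM} J. F. Adams and H. R. Margolis, Modules over the Steenrod algebra, Topology 10 (1971), 271--282.

\bibitem[An]{An} D. J. Anick, A counterexample to a conjecture of Serre, Ann. of Math. 115 (1982), 1--33.

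\bibitem[Av1]{Av1} L. L. Avramov, Local algebra and rational homotopy, Ast\'erisque 113--114 (1984), 15--43.

\bibitem[Av2]{Av2} L. L. Avramov, Homological asymptotics of modules over local rings, in: Commutative algebra (Berkeley, 1987), MSRI Publ. 15, Springer, 1989, 33--62.

\bibitem[Av3]{Av3} L. L. Avramov, Infinite free resolutions, in: Six lectures on commutative algebra, Progr. Math. 166, Birkh\"auser, 1998, 1--118.

\bibitem[AGP]{AGP} L. L. Avramov, V. N. Gasharov and I. V. Peeva, Complete intersection dimension, Publ. Math. IH\'ES 86 (1997), 67--114.

\bibitem[AIN]{AIN} L. L. Avramov, S. B. Iyengar and A. Neeman, Big Cohen--Macaulay modules, morphisms of perfect complexes, and intersection theorems in local algebra, Doc. Math. 23 (2018), 1601--1619.

\bibitem[BL]{BL} M. K. Brown and J. Lyle, Derived complete intersections and polynomial growth of Betti numbers over dg-algebras, arXiv:2605.11105.

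\bibitem[DDJO]{DDJO} M. W. Davis, J. Dymara, T. Januszkiewicz and B. Okun, Weighted $L^2$-cohomology of Coxeter groups, Geom. Topol. 11 (2007), 47--138.

\bibitem[FHT1]{FHT1} Y. F\'elix, S. Halperin and J.-C. Thomas, The homotopy Lie algebra for finite complexes, Publ. Math. IH\'ES 56 (1982), 179--202.

\bibitem[FHT2]{FHT2} Y. F\'elix, S. Halperin and J.-C. Thomas, Elliptic spaces II, Enseign. Math. 39 (1993), 25--32.

\bibitem[Fe]{Fe} W. Feller, An introduction to probability theory and its applications, Vol. II, 2nd ed., Wiley, 1971.

\bibitem[Ge]{Ge} A. Gerko, On the structure of the set of semidualizing complexes, Illinois J. Math. 48 (2004), 965--976.

\bibitem[Gu]{Gu} T. H. Gulliksen, A change of ring theorem with applications to Poincar\'e series and intersection multiplicity, Math. Scand. 34 (1974), 167--183.

\bibitem[Ho]{Ho} M. J. Hopkins, Global methods in homotopy theory, in: Homotopy theory (Durham, 1985), LMS Lecture Note Ser. 117, Cambridge Univ. Press, 1987, 73--96.

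\bibitem[KS]{KS} M. Kashiwara and P. Schapira, Sheaves on manifolds, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem[Le]{Le} J. Lescot, Asymptotic properties of Betti numbers of modules over certain rings, J. Pure Appl. Algebra 38 (1985), 287--298.

\bibitem[Pe]{Pe} I. Peeva, Exponential growth of Betti numbers, J. Pure Appl. Algebra 126 (1998), 317--323.

\bibitem[PSY]{PSY} M. Porta, L. Shaul and A. Yekutieli, On the homology of completion and torsion, Algebr. Represent. Theory 17 (2014), 31--67.

\bibitem[Ra]{Ra} M. Ramras, Sequences of Betti numbers, J. Algebra 66 (1980), 193--204.

\bibitem[Sh]{Sh} L. Shaul, Completion and torsion over commutative DG rings, Israel J. Math. 232 (2019), 531--588.

\bibitem[Su]{Su} L.-C. Sun, Growth of Betti numbers of modules over generalized Golod rings, J. Algebra 199 (1998), 88--93.

\end{thebibliography}

\end{document}
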